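# Invertible stable ∞-categories and the Brauer groups of the sphere, K-theory and TMF

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every invertible presentable stable ∞-category is equivalent to the ∞-category of spectra, and we classify invertible linear categories over every connective $E_\infty$-ring. Over an even periodic ring with regular noetherian $\pi_0$, we prove that every invertible linear category is étale locally trivial, up to a Clifford algebra. This gives $\mathrm{Br}(KU)=0$ and $\mathrm{Br}(KO)=\mathbb Z/2$, and answers the question of Antieau, Meier and Stojanoska on $\mathrm{Br}(TMF)$.

## 1. Introduction

Ando, Blumberg and Gepner [ABG] describe twists of a cohomology theory $R$ as families of invertible $R$-modules. In their Appendix A, following Douglas [Do], they twist parametrized stable homotopy theory itself by families of invertible $R$-linear categories. They impose compact generation as part of the definition. We determine the invertible categories in the main cases, without that assumption.

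For an $E_\infty$-ring $R$, let $\mathrm{Pr}_R=\mathrm{Mod}_{\mathrm{Mod}_R}(\mathrm{Pr}^L)$. An invertible object of $\mathrm{Pr}_R$ is *trivial* if it is equivalent to $\mathrm{Mod}_R$. There are groups
$$\mathrm{LBr}(R)\subseteq \mathrm{Br}(R)\subseteq \mathrm{Br}^{\rm big}(R)$$
consisting of the étale locally trivial, the compactly generated, and all invertible objects. The middle group classifies Azumaya algebras up to Morita equivalence.

### What was known

* For connective $R$, Toën [To] and Antieau–Gepner [AG] proved that $\mathrm{LBr}(R)=\mathrm{Br}(R)\cong H^1_{\text{ét}}(\pi_0R,\mathbb Z)\times H^2_{\text{ét}}(\pi_0R,\mathbb G_m)$.
* The problem of determining $\mathrm{Br}^{\rm big}$ goes back to Toën. Stefanich [St] proved $\mathrm{Br}=\mathrm{Br}^{\rm big}$ for connective rings with finitely many nonzero homotopy groups. This excludes $\mathbb S$, $ku$, $MU$ and $tmf$. Ramzi [Ra] records the existence of invertible stable categories that are not compactly generated as an open problem.
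* For $KU$, $KO$ and $TMF$, only subgroups of $\mathrm{Br}$ had been computed. Gepner–Lawson [GL] showed that $\ker(\mathrm{Br}(KO)\to\mathrm{Br}(KU))=\mathbb Z/2$. Antieau–Meier–Stojanoska [AMS] showed that $\mathrm{LBr}(KU)=0$ and $\mathrm{LBr}(KO)=\mathbb Z/2$.
* Let $\mathrm{LBr}(\mathcal M,\mathcal O)\subseteq\mathrm{Br}(TMF)$ be the classes that are trivial on an étale cover of the moduli stack of elliptic curves. It is computed in [AMS] up to a finite 2-group. The introduction of [AMS] asks whether it is all of $\mathrm{Br}(TMF)$, and asks the analogous question for regular even periodic stacks. In the $K(n)$-local setting, local triviality fails badly [HL].

### New results

**Theorem A.** *Let $R$ be any connective $E_\infty$-ring. Every invertible object of $\mathrm{Pr}_R$ is étale locally trivial and compactly generated. Hence*
$$\mathrm{Br}^{\rm big}(R)\cong H^1_{\text{ét}}(\pi_0R,\mathbb Z)\times H^2_{\text{ét}}(\pi_0R,\mathbb G_m).$$
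*In particular, every invertible presentable stable ∞-category is equivalent to $\mathrm{Sp}$.*

So the Picard space of $\mathrm{Pr}^L_{\rm st}$ is $B\mathrm{Pic}(\mathbb S)$. Every family of invertible stable categories over a space is therefore one of the twists of [Do, ABG].

Call $R$ *regular periodic* if it is weakly even periodic and $R_0=\pi_0R$ is regular noetherian. If $R_0$ is a domain, the *rank* of a perfect $R$-module $A$ is the generic rank of $\pi_0A\oplus\pi_1A$.

**Theorem B.** *Let $R$ be regular periodic, with $R_0$ a domain.*

1. $\mathrm{Br}^{\rm big}(R)=\mathrm{Br}(R)$.
2. *The rank of an Azumaya $R$-algebra is a square or twice a square. The algebra is étale locally trivial exactly when its rank is a square.*
3. *If $2$ is not a unit in $R_0$, every Azumaya $R$-algebra is étale locally trivial.*

**Corollary C.** *For each of the following rings, $\mathrm{Br}^{\rm big}=\mathrm{Br}$, and:*

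1. $\mathrm{Br}(KU)=0$ *and* $\mathrm{Br}(KO)=\mathbb Z/2$.
2. $\mathrm{Br}(TMF)=\mathrm{LBr}(\mathcal M,\mathcal O)$. *Hence $\mathrm{Br}(TMF)[1/2]=\mathbb Z/3$, and $\mathrm{Br}(TMF)_{(2)}$ surjects onto $(\mathbb Z/2)^\infty$ with kernel of order at most $8$.*
3. *For a Lubin–Tate spectrum $E$ with algebraically closed residue field of characteristic $p$, $\mathrm{Br}(E)$ is $\mathbb Z/2$ if $p$ is odd and $0$ if $p=2$.*

We do not decide whether $\mathrm{Br}=\mathrm{Br}^{\rm big}$ for all nonconnective rings, and we do not remove the finite ambiguity in [AMS].

### Methods

An invertible category comes with no t-structure, so an Adams tower in it has no evident reason to converge. We construct a substitute for connectivity that loses a constant in each extension. Grouping extensions dyadically makes the total loss logarithmic, while the gain along the tower is linear. The same device underlies the Aoki–Rolewicz theorem on quasi-norms.

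For Theorem B we lift a generator from the residue field, one parameter at a time. A minimality argument at the generic point of each divisor kills the obstructions. Our treatment of the residue field draws on Stefanich's semisimple case [St], on [BRS, §8] and [HL], and on Block's work on differentiably simple rings [Bl].

## 2. Preliminaries

Tensor products are over $R$ unless marked otherwise. For an $E_1$-$R$-algebra $S$, write $\mathcal C_S=\mathrm{LMod}_S(\mathcal C)=\mathrm{LMod}_S\otimes\mathcal C$.

Fix an invertible $\mathcal C\in\mathrm{Pr}_R$ and an equivalence $\mathcal C\otimes\mathcal D\simeq\mathrm{Mod}_R$, written $c\boxtimes d\mapsto c\cdot d$. This is a duality pairing. It identifies $\mathcal C\otimes\mathcal D$ with the $R$-linear colimit-preserving endofunctors of $\mathcal C$, where $c\boxtimes d$ acts by $x\mapsto c\otimes(x\cdot d)$. The coevaluation is also an equivalence, so the object $\Delta$ corresponding to $\mathrm{id}_{\mathcal C}$ is compact.

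We use the following known facts. For (F3) and (F4), see [Lu, D.7], [Ef] and [Ra].

**(F1)** [To, AG] $\mathcal C$ is compactly generated if and only if $\mathcal C\simeq\mathrm{LMod}_A$ for an Azumaya algebra $A$. This means that $A$ is a compact generator of $\mathrm{Mod}_R$ and $A\otimes A^{op}\simeq\mathrm{End}_R(A)$. Such an $A$ is a perfect bimodule over itself. If $R$ is connective, it is étale locally trivial.

**(F2)** [Lu, D.5.3] An $R$-linear category that is compactly generated on an étale cover is compactly generated. For nonconnective $R$, apply this over $\tau_{\ge0}R$.

**(F3)** The functor $\mathcal C\otimes-$ preserves limits. The categories $\mathcal C$ and $\mathcal D$ are also dual over $\mathrm{Sp}$, so $x\mapsto(x\cdot-)$ is an equivalence $\mathcal C\simeq\mathrm{Fun}^L(\mathcal D,\mathrm{Sp})$.

**(F4)** For a dualizable stable category $\mathcal D$, the functor $\mathrm{colim}:\mathrm{Ind}(\mathcal D)\to\mathcal D$ has a fully faithful left adjoint $\hat y$. Write $\hat y(d)=\{d_i\}$. A morphism to $d$ is *compact* if it factors through some $d_i$.

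* Compact morphisms form an ideal, and each is a composite of two compact morphisms. An object is compact exactly when its identity is.
* $\mathcal D$ is generated by the colimits $d$ of sequences $d_0\to d_1\to\cdots$ of compact morphisms. For these, $\hat y(d)=\{d_n\}$.
* Functors with colimit-preserving right adjoints preserve compact morphisms.
* If $w$ and $u$ are compact, so is $w\boxtimes u$. In particular, $w\cdot u$ factors through a perfect module.

**(F5)** [Ef, section on extensions of compactly generated categories] Suppose a dualizable category has a localizing subcategory that is generated by compact objects of the ambient category and has compactly generated quotient. Then the ambient category is compactly generated.

Call $L\in\mathcal C$ a *line* if $L\otimes-:\mathrm{Mod}_R\to\mathcal C$ is an equivalence.

**Lemma 2.1.** *If $L\cdot L'\simeq R$ for some $L'\in\mathcal D$, then $L$ is a line.*

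*Proof.* Let $F$ and $F'$ be the functors defined by $L$ and $L'$. The equivalence $F\otimes F'$ equals both $(\mathcal C\otimes F')\circ F$ and $(F\otimes\mathcal D)\circ F'$. So $F$ has a left inverse and $F\otimes\mathcal D$ has a right inverse. Since $\mathcal D$ is invertible, $F$ has a right inverse too. ∎

**Lemma 2.2.** *Let $S=\mathrm{colim}\,S_i$ be a filtered colimit of $E_\infty$-$R$-algebras. If $\mathcal C_S$ is trivial, then so is some $\mathcal C_{S_i}$.*

*Proof.* The functor $\hat y$ embeds $\mathcal C$ in $\mathcal C'=\mathrm{Ind}(\mathcal C^{\omega_1})$. It is $R$-linear, has a colimit-preserving right adjoint, and has compactly generated quotient $\mathcal C''$. These properties survive base change, so
$$\mathcal C_S^\omega=\ker\big((\mathcal C'_S)^\omega\to(\mathcal C''_S)^\omega\big).$$
The right side commutes with filtered colimits in $S$. Hence lines $L\in\mathcal C_S$ and $L'\in\mathcal D_S$ with $L\cdot L'\simeq S$ descend to compact objects over some $S_i$. Their pairing is a perfect module, so it is equivalent to the unit at some later stage. Apply Lemma 2.1. ∎

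## 3. Connective rings

In this section $R$ is connective.

### A substitute for connectivity

Call a map $M\to N$ of $R$-modules *$n$-small* if it factors through an $n$-connective module. Equivalently, its composite with every map from $N$ to an $(n-1)$-truncated module is null.

**Lemma 3.1.** *Suppose given cofiber sequences $X_i\to Y_i\to Z_i$ for $i=0,1,2$, with a map from each to the next. If $Z_0\to Z_1$ and $X_1\to X_2$ are $n$-small, then so is $Y_0\to Y_2$.*

*Proof.* The map $Y_1\to\tau_{<n}Y_2$ vanishes on $X_1$, so it factors through $Z_1$. The resulting map vanishes on $Z_0$. ∎

For $x\in\mathcal C$ and a compact morphism $v$ of $\mathcal D$, put
$$\nu_v(x)=\sup\{n: x\cdot v\text{ is $n$-small}\}\in\mathbb Z\cup\{\pm\infty\}.$$
Suspension raises this number by one. It does not decrease on passing to a retract or on tensoring with a connective module. Call $x$ *bounded below* if $\nu_v(x)>-\infty$ for all compact $v$. Make the symmetric definition in $\mathcal D$.

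**Lemma 3.2.** *Let $v,v'$ be composable compact morphisms.*

1. *For a cofiber sequence $x\to y\to z$, we have $\nu_{v'v}(y)\ge\min(\nu_{v'}(x),\nu_v(z))$.*
2. $\nu_{v'v}(\prod x_i)\ge\inf_i\nu_v(x_i)$.
3. *If $\nu_v(x)=\infty$ for all compact $v$, then $x=0$.*

*Proof.* Part (1) is Lemma 3.1.

For (2), given an exact functor $G:\mathcal D\to\mathrm{Sp}$, set $G^c(d)=\mathrm{colim}\,G(d_j)$, where $\hat y(d)=\{d_j\}$. Since $\hat y$ is left adjoint to colim, $G\mapsto G^c$ is right adjoint to the inclusion of colimit-preserving functors into exact functors. Put $F(d)=\prod_i(x_i\cdot d)$. By (F3), $(\prod x_i)\cdot-\simeq F^c$.

Thus $N(d)=\mathrm{fib}\big((\prod x_i)\cdot d\to F(d)\big)$ satisfies $N^c=0$. If $d$ is the target of $v'$, the $R$-module map $N(v')$ factors through $\mathrm{colim}\,N(d_j)=0$. Products of $n$-small maps are $n$-small. Now apply Lemma 3.1 to $N\to(\prod x_i)\cdot-\to F$.

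For (3), we have $x\cdot d=\mathrm{colim}\,x\cdot d_j$, and each $x\cdot d_j\to x\cdot d$ is zero on homotopy groups. So $x\cdot d=0$ for all $d$, and $x=0$ by (F3). ∎

Compactness of $\Delta$ enters through the following induction principle.

**Lemma 3.3.** *Let $\mathcal I$ be a class of morphisms of $\mathcal C\otimes\mathcal D$ such that:*

* *$\mathcal I$ is closed under shifts and under composition with arbitrary morphisms;*
* *$\mathcal I$ contains $w\boxtimes u$ whenever $w$ and $u$ are compact;*
* *Lemma 3.1 holds with "in $\mathcal I$" in place of "$n$-small".*

*Then $\mathrm{id}_\Delta\in\mathcal I$.*

*Proof.* Call an ind-object $\{\Phi_i\}$ *negligible* if for every $i$ some transition map $\Phi_i\to\Phi_j$ lies in $\mathcal I$. Equivalently, every map to it from a constant object factors through a morphism of $\mathcal I$ between constant objects.

Negligible objects are closed under shifts and filtered colimits. They are closed under extensions by the third hypothesis, because a cofiber sequence of ind-objects can be represented levelwise. So the objects $\Phi$ with $\hat y(\Phi)$ negligible form a localizing subcategory.

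If $c=\mathrm{colim}\,c_n$ and $d=\mathrm{colim}\,d_n$ along compact morphisms, then $\hat y(c\boxtimes d)=\{c_n\boxtimes d_n\}$ is negligible. These objects generate, so $\hat y(\Delta)$ is negligible. It is constant because $\Delta$ is compact. ∎

**Proposition 3.4.**

1. *There is a compact morphism $u$ of $\mathcal D$ with the following property. For every compact $v$ there is an integer $a_v$ such that $\nu_v(x)\ge\nu_u(x)-a_v$ for all $x\in\mathcal C$.*
2. *If $x\in\mathcal C$ and $y\in\mathcal D$ are bounded below, then so is the module $x\cdot y$.*

*Proof.* Regard morphisms $\varphi$ of $\mathcal C\otimes\mathcal D$ as natural transformations of endofunctors of $\mathcal C$.

(1) Put $\varphi$ in $\mathcal I$ if there is a compact $u$ such that, for every compact $v$, there is an $a$ with
$$x\cdot u\text{ is $n$-small}\ \Longrightarrow\ \varphi(x)\cdot v\text{ is $(n-a)$-small},\qquad\text{for all }x\text{ and }n.$$
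The first hypothesis of Lemma 3.3 is clear. For the second, $(w\boxtimes u)(x)\cdot v=(w\cdot v)\otimes(x\cdot u)$, and $w\cdot v$ factors through a perfect, hence bounded below, module. For the third, take the direct sum of the two witnesses $u$, factor $v$ into two compact morphisms, and apply Lemma 3.1. The conclusion $\mathrm{id}_\Delta\in\mathcal I$ is (1).

(2) Put $\varphi$ in $\mathcal I$ if $\varphi(x)\cdot y$ is $n$-small for some $n$. Since $(w\boxtimes u)(x)\cdot y=(w\cdot y)\otimes(x\cdot u)$, Lemma 3.3 applies. So the identity of $x\cdot y$ is $n$-small for some $n$. ∎

Fix $u$ as in (1) and write $\nu=\nu_u$. Factor $u$ into two compact morphisms. Lemma 3.2 and Proposition 3.4 then give a constant $a\ge0$ such that
$$\nu(y)\ge\min(\nu(x),\nu(z))-a,\qquad \nu\Big(\prod x_i\Big)\ge\inf_i\nu(x_i)-a \tag{$*$}$$
for all cofiber sequences $x\to y\to z$ and all products. Moreover, $\nu(x)=\infty$ implies $x=0$, and $\nu(x)>-\infty$ implies that $x$ is bounded below.

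**Proposition 3.5 (convergence).** *Let $\cdots\to T_1\to T_0\to T_{-1}=0$ be a tower in $\mathcal C$ with limit $T$. Suppose there is a constant $b$ with $\nu(\mathrm{fib}(T_s\to T_{s-1}))\ge s-b$ for all $s$. Then there is a constant $b'$ with*
$$\nu(\mathrm{fib}(T\to T_{n-1}))\ge n-b'\quad\text{for all }n\ge0.$$

*Proof.* Put $G[p,q)=\mathrm{fib}(T_{q-1}\to T_{p-1})$. There are cofiber sequences $G[q,r)\to G[p,r)\to G[p,q)$. Bisecting intervals and using $(*)$ gives, by induction on $k$,
$$\nu(G[p,q))\ge p-b-ak\qquad\text{if }q-p\le2^k.$$
Cut an arbitrary interval $[n,q)$ at the points $n+2^k-1$, for $k\ge0$. The $k$-th block starts at $n+2^k-1$ and has length at most $2^k$. Split off the blocks in order, starting with $k=0$. The $k$-th block is then involved in at most $k+1$ uses of $(*)$. Hence
$$\nu(G[n,q))\ge n-b+\min_{k\ge0}\big(2^k-1-a(2k+1)\big).$$
The minimum is finite and does not depend on $n$ or $q$.

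Finally, $\mathrm{fib}(T\to T_{n-1})=\lim_qG[n,q)$ is the fiber of an endomorphism of $\prod_qG[n,q)$. By $(*)$, passing to this fiber loses at most a further $2a+1$. ∎

### Lifting a line

We use the standard form of Nakayama's lemma: if $B$ is connective, $M$ is a bounded below $B$-module, and $M\otimes_B\pi_0B\simeq\pi_0B$, then $M\simeq B$.

**Theorem 3.6.** *If $\mathcal C_{\pi_0R}$ is trivial, then $\mathcal C$ is trivial.*

*Proof.* Let $B^s=(\pi_0R)^{\otimes(s+1)}$ be the Amitsur complex, and let $N^s$ denote the total fiber of the codegeneracies in degree $s$. The module
$$N^s(B^\bullet)\simeq B^0\otimes(B^0/R)^{\otimes s}$$
is $2s$-connective.

*Step 1: there are coherently compatible lines $L^s\in\mathcal C_{B^s}$.* Let $X^s$ be the space of lines in $\mathcal C_{B^s}$. We must show that $\mathrm{Tot}\,X^\bullet$ is nonempty.

Codegeneracies preserve the vertex $0$. So a point of $X^0$ identifies the $s$-th matching map of $X^\bullet$ with that of $\mathrm{Pic}(B^\bullet)=\Omega^\infty\mathrm{pic}(B^\bullet)$. This map is surjective on homotopy groups. The homotopy groups of its fiber are the normalized cochains $N^s\pi_t\mathrm{pic}(B^\bullet)$.

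For $s\ge1$ these vanish when $t=0$, by Nakayama's lemma, and when $t=1$, since $\pi_0B^s=\pi_0R$. For $t\ge2$ they equal $\pi_{t-1}N^s(B^\bullet)$. So the matching fibers are $2s$-connected. Hence every map $\mathrm{Tot}_sX^\bullet\to\mathrm{Tot}_{s-1}X^\bullet$ is surjective on $\pi_0$, and the limit is nonempty.

*Step 2: estimates.* Regard $L^\bullet$ as a cosimplicial object of $\mathcal C$, and put $T_n=\mathrm{Tot}_nL^\bullet$ and $L=\mathrm{Tot}\,L^\bullet$. Using the vertex $0$ again,
$$\mathrm{fib}(T_s\to T_{s-1})\simeq L^0\otimes_{B^0}\Sigma^{-s}N^s(B^\bullet).$$
The map $L^0\cdot u$ is a compact morphism of $B^0$-modules, so it factors through a $(-b)$-connective $B^0$-module for some $b$. The displayed object therefore has $\nu\ge s-b$. By Proposition 3.5, $L$ is bounded below and $\nu(\mathrm{fib}(L\to T_n))\to\infty$.

*Step 3: $B^0\otimes L\simeq L^0$.* We have $B^0\otimes L^\bullet\simeq L^{1+\bullet}\simeq L^0\otimes B^\bullet$. This cosimplicial object is split, with limit $L^0$. We obtain $B^0$-linear maps
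$$B^0\otimes L\xrightarrow{\,f\,}L^0\xrightarrow{\,g_n\,}B^0\otimes T_n.$$
In $\mathcal C$, each $g_n$ has a retraction, because $g_0$ does. So $\mathrm{fib}(f)$ is a retract of $\mathrm{fib}(g_nf)=B^0\otimes\mathrm{fib}(L\to T_n)$ for every $n$. Hence $\nu(\mathrm{fib}f)=\infty$, and $f$ is an equivalence.

*Step 4.* Apply the same construction to $\mathcal D$, starting from the line inverse to $L^0$. This gives a bounded below $L'\in\mathcal D$ with $(L\cdot L')\otimes B^0\simeq B^0$. By Proposition 3.4(2), $L\cdot L'$ is bounded below, so $L\cdot L'\simeq R$. By Lemma 2.1, $L$ is a line. ∎

**Proof of Theorem A.** By Stefanich's theorem quoted in §1, $\mathcal C_{\pi_0R}$ is compactly generated. By (F1), it is trivial on an étale cover. Lift this cover to $R\to R'$. Theorem 3.6 shows that $\mathcal C_{R'}$ is trivial, and (F2) shows that $\mathcal C$ is compactly generated. The formula now follows from [AG]. Both cohomology groups vanish when $\pi_0R=\mathbb Z$. ∎

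## 4. Regular periodic rings

Write $R_*=\pi_*R$. Suppose that $2$ is invertible and that $u\in\pi_2R$ is a unit. By [GL, §7.1], there is an Azumaya algebra $Cl$ with $\pi_*Cl=R_*[t]/(t^2-u)$, where $|t|=1$. We call any such algebra a *Clifford algebra*. It has rank $2$.

**Theorem 4.1.** *Let $R$ be regular periodic, with $R_0$ strictly henselian local, and let $\mathcal C$ be invertible. Then either $\mathcal C$ is trivial, or $2$ is a unit and $\mathcal C_{Cl}$ is trivial for every Clifford algebra $Cl$.*

**Theorem 4.1 implies Theorem B.** Apply Theorem 4.1 to the strict henselizations of $R$, and use Lemma 2.2. Each prime has an étale neighbourhood on which $\mathcal C$ or $\mathcal C_{Cl}$ is trivial. By (F2) and (F1), $\mathcal C\simeq\mathrm{LMod}_A$ with $A$ Azumaya.

Rank is multiplicative, and a trivial Azumaya algebra has nonzero square rank. So the rank of $A$ is a square in the first case and twice a square in the second. Thus the same case occurs at every prime. The second case requires $2$ to be a unit at every prime. ∎

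We prove Theorem 4.1 by induction on $n=\dim R_0$. By the argument just given, we may use Theorem B for $R[1/x]$ whenever $x$ is a nonzero element of the maximal ideal $\mathfrak m$.

Choose a regular system of parameters $x_1,\dots,x_n$. The quotient of an even $E_\infty$-ring by a nonzerodivisor admits an $E_1$-algebra structure [An, §3]. Choose such structures and put
$$Q_j=R/x_1\otimes\cdots\otimes R/x_j,\qquad K=Q_n.$$
Then $Q_0=R$, and $K_*=k[u^{\pm1}]$ for the separably closed residue field $k$.

A *$Q_j$-line* is a compact generator $L$ of $\mathcal C_{Q_j}$ such that $R_*\to\pi_*\mathrm{End}(L)$ is surjective with kernel $(x_1,\dots,x_j)$. A $Q_0$-line is a line.

### Step 1. Compact generation

**Lemma 4.2.** *$\mathcal C$ is compactly generated.*

*Proof.* We first treat $\mathcal C_K$. Call a morphism $f$ *regular* if $f\simeq fhf$ for some $h$. Every map of $K$-modules is regular. Regularity passes to retracts and to images under functors.

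The two functors $\mathcal C\otimes\mathcal C\otimes\mathcal D\to\mathcal C$ sending $(z,c,d)$ to $z\otimes(c\cdot d)$ and to $c\otimes(z\cdot d)$ are equivalences. They therefore differ by tensoring with an invertible module. So for $M=c\cdot d$, the endofunctor $-\otimes M$ of $\mathcal C$ factors $R$-linearly through $\mathrm{Mod}_R$. On $\mathcal C_K$ it factors through $\mathrm{LMod}_K$.

The modules $c\cdot d$ generate $\mathrm{Mod}_R$, so we can choose $M$ with $K\otimes M\ne0$. Let $g$ be a compact morphism of $\mathcal C$, and put $f=K\otimes g$. Then $f\otimes M$ is regular. It is also a nonempty sum of shifts of $f$, because $K\otimes M$ is a free $K$-module. So $f\simeq fhf$ for some $h$.

The image of the compact idempotent $fh$ is a compact object through which $f$ factors. By (F4), $\mathcal C_K$ is generated by colimits of sequences of such maps $f$. Hence it is compactly generated.

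Now descend on $j$. The restriction $\mathcal C_{Q_j}\to\mathcal C_{Q_{j-1}}$ has a colimit-preserving right adjoint, whose underlying functor is $N\mapsto\Sigma^{-1}N/x_j$. So restriction sends compact generators to compact objects that generate the kernel of inverting $x_j$. The quotient $(\mathcal C[1/x_j])_{Q_{j-1}}$ is compactly generated, by the induction on dimension. Apply (F5). ∎

From now on, $\mathcal C=\mathrm{LMod}_A$ with $A$ Azumaya. Mapping spectra between compact objects of $\mathcal C_{Q_j}=\mathrm{LMod}_{Q_j\otimes A}$ have finitely generated homotopy over $R_*$.

### Step 2. The closed point

The algebra $K$ need not be homotopy commutative, so the next lemma does not follow from the Künneth formula alone.

**Lemma 4.3.** *The graded algebra $H=\pi_*(K\otimes A)$ is simple, with graded centre $K_*$.*

*Proof.* Let $\mu$ be the product of $K$, and let $\beta_i:K\to\Sigma K$ be the Bockstein of the $i$-th factor. The $\beta_i$ anticommute and square to zero. Each is a derivation: on $R/x_i\otimes R/x_i$ the defect in the Leibniz rule factors through the top cell, where it vanishes by evenness (compare [Str]).

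Write $\beta_I=\prod_{i\in I}\beta_i$. By the Künneth formula, the maps $\mu(\beta_I\otimes\beta_J)$ form a $K_*$-basis of $\pi_*\mathrm{Hom}_R(K\otimes K,K)$. All elements and ideals below are homogeneous.

*(a) The algebra $\mathrm{End}_{K_*}(H)$ is generated by left multiplications, right multiplications and the $\beta_i$.*

The Azumaya condition gives $\mathrm{End}_{K_*}(H)=\pi_*(K\otimes A\otimes A^{op})$. This is generated by $\pi_*(K\otimes A)$ and $\pi_*(K\otimes A^{op})$. The first acts by left multiplication. An element $b$ of the second acts by right multiplication, computed with the opposite product on $K$. Expanding that product in the basis above, $b$ acts by
$$h\mapsto\sum\pm\, c_{IJ}\,\beta_I(h)\,\beta_J(b),\qquad c_{IJ}\in K_*.$$

*(b) No element $\beta_ih$ is a unit.*

Otherwise $1$ is a $\beta_i$-boundary, so the complex $(H,\beta_i)$ is acyclic. Let $S=\bigotimes_{j\ne i}R/x_j$. Then $\pi_*(S\otimes A)$ is finitely generated over the graded discrete valuation ring $S_*$. It is not torsion, because $A$ generates $\mathrm{Mod}_R$. A generator of a free summand reduces to a $\beta_i$-cycle in $H$. This cycle is not a boundary, since boundaries are reductions of $x_i$-torsion elements. This contradicts acyclicity.

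*(c) $H$ is simple.*

By (a), a proper two-sided ideal that is stable under all the $\beta_i$ is zero. Let $P$ be a maximal two-sided ideal. By the Leibniz rule, $\sum_I\beta_I(P^{n+1})$ is a stable ideal contained in $P$. So $P$ is nilpotent.

If the ideal $P+\beta_iP$ were all of $H$, some $\beta_ih$ would lie in $1+P$ and would be a unit, contradicting (b). So $P$ is stable under every $\beta_i$, and $P=0$.

*(d) The graded centre is $K_*$.*

The graded centre is stable under the $\beta_i$, and its nonzero elements are units by (c). By (b), it is killed by every $\beta_i$. By (a), multiplication by a central element is therefore central in $\mathrm{End}_{K_*}(H)$, and so is a scalar. ∎

By the graded Wedderburn theorem, $H$ is a matrix algebra over a graded division algebra $W$ with graded centre $K_*$. As $k$ is separably closed, $W_0$ is a purely inseparable field extension of $k$. Conjugation by any homogeneous unit fixes $W_0$, so $W_0=k$. There are two cases.

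* $W=K_*$. Then $\dim_{K_*}H$ is a square, and a rank one idempotent of $H$ cuts out a $K$-line.
* $W$ has dimension $2$, with an odd generator. Then $\dim_{K_*}H$ is twice a square. Also $\mathrm{char}\,k\ne2$, since otherwise that generator would be central.

In the second case, replacing $A$ by $A\otimes Cl$ doubles $\dim H$ and so puts us in the first case. **It remains to show that if $\mathcal C$ has a $K$-line, then $\mathcal C$ is trivial.**

### Step 3. Lifting over a complete ring

The long exact sequence and Nakayama's lemma give the following fact.

**(N)** Let $N$ be a module over a local regular periodic ring, with finitely generated homotopy, and let $x$ lie in the maximal ideal. If $\pi_*(N/x)$ is even, then $\pi_*N$ is even, $x$ acts injectively on it, and $\pi_*(N/x)=(\pi_*N)/x$.

**Proposition 4.4.** *Let $R$ be local and regular periodic, and let $\mathcal C=\mathrm{LMod}_A$ with $A$ Azumaya. Put $x=x_j$, $S=Q_{j-1}$ and $T=Q_j$. If $R_0$ is $x$-adically complete and there is a $T$-line $X$, then there is an $S$-line.*

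*Proof.* Let $\mathfrak q=(x_1,\dots,x_j)$, so that $T_0=R_0/\mathfrak q$ is a domain. Let $\rho:\mathcal C_S\to\mathcal C_T$ be right adjoint to restriction. Its underlying functor is $N\mapsto\Sigma^{-1}N/x$. So $X$ is compact in $\mathcal C_S$, and
$$h(N):=\pi_*\mathrm{Hom}_{\mathcal C_S}(X,N)=\pi_*\mathrm{Hom}_{\mathcal C_T}(X,\rho N)$$
is a $T_*$-module that vanishes exactly when $N/x=0$.

*(a) The module $h(X)$ is free on the identity and one odd class $\beta$.*

Put $E=R/x$. Then $\pi_*(E\otimes E^{op})$ is free over $E_*$ on $1$ and an odd class $\alpha$. We have $\alpha^2=0$, because $\alpha^2\in E_*$ acts as zero on $E_*$. The fiber of the multiplication $E\otimes E\to E$ has homotopy $\Sigma E_*$. It is equivalent to $\Sigma E$ as a bimodule: the groups $\mathrm{Ext}_{E_*[\alpha]/\alpha^2}(E_*,E_*)$ lie in even total degrees, so there is no obstruction to realizing the isomorphism on homotopy.

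This gives a cofiber sequence $\Sigma X\to E\otimes X\to X$ in $\mathcal C_T$, whose connecting map is some $g\in T_*$. Note that $h(X)=\pi_*\mathrm{Hom}_{\mathcal C_T}(E\otimes X,X)$. If $g\ne0$, then $h(X)_{\mathfrak q}=0$, and so $X_{\mathfrak q}=0$. This is impossible, since $(T_*)_{\mathfrak q}\ne0$. So $g=0$, which proves (a).

*(b) There is a sequence $X=X_1\to X_2\to\cdots$ of compact objects of $\mathcal C_S$ with the following properties. The module $h(X_a)$ is free on the structure map $i_a:X\to X_a$ and an odd class $\beta_a:\Sigma^{-1}X\to X_a$. The next term is $X_{a+1}=\mathrm{cofib}(\beta_a)$.*

Suppose $X_1,\dots,X_a$ have been constructed, and define $X_{a+1}$ as stated. By parity, $\beta_a\circ\beta=\theta\,i_a$ for some $\theta\in T_*$. If $\theta=0$, the long exact sequence shows that $h(X_{a+1})$ has the required form. If $\theta\ne0$, it shows that $h(X_{a+1})_{\mathfrak q}=0$. We rule this out.

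Localize $R$ at $\mathfrak q$ for the rest of (b). On compact objects, $h$ now takes values in finite-dimensional vector spaces over the graded field $(T_*)_{\mathfrak q}$. There are compact objects $Z$ with $Z[1/x]\ne0$, for example $(S\otimes A)_{\mathfrak q}$. Choose one with $\dim h(Z)$ minimal. By Nakayama's lemma $Z/x\ne0$, so after shifting $Z$ there is a nonzero map $v:X\to Z$.

Suppose $v$ has been extended to $\varphi:X_b\to Z$, where $b\le a$. If $\varphi\beta_b\ne0$, then $\varphi\beta_b$ and $v=\varphi i_b$ are nonzero and of opposite parity, so $h(\varphi)$ is injective. The cofiber of $\varphi$ is then compact, agrees with $Z$ after inverting $x$, and has smaller $\dim h$. This contradicts minimality.

Hence $\varphi\beta_b=0$, and $\varphi$ extends over $X_{b+1}$. By induction, $v$ factors through $X_{a+1}$. So $h(X_{a+1})_{\mathfrak q}\ne0$, which proves (b).

*(c) Construction of the $S$-line.*

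Put $X_\infty=\mathrm{colim}\,X_a$. Then $h(X_\infty)$ is free on the structure map, so the adjoint map $X\to\rho X_\infty$ is an equivalence. Let $L$ be the $x$-completion of $\Sigma^{-1}X_\infty$. Then $L/x\simeq X$ in $\mathcal C_S$, and $h(L)=h(\Sigma^{-1}X_\infty)$.

Since $L$ and $R$ are $x$-complete and $\pi_*(L/x)$ is finitely generated, $\pi_*L$ is finitely generated. As $S_*$ is regular, $L$ is a perfect $S$-module. As $A$ is a perfect bimodule, $L$ lies in the thick subcategory generated by $A\otimes L$. So $L$ is compact in $\mathcal C_S$.

Next, $\mathrm{End}(L)/x\simeq\mathrm{Hom}(\Sigma^{-1}X,L)$ has homotopy $T_*$. By (N), the ring $B_*=\pi_*\mathrm{End}(L)$ is even and $x$-torsion free, and $B_0/x\cong T_0$ as an $R_0$-module. Hence $B_0/\mathfrak mB_0$ is one-dimensional, and $R_0\to B_0$ is surjective.

It follows that $B_0$ is regular local of dimension $n-j+1$, and in particular a domain. The elements $x_1,\dots,x_{j-1}$ act nilpotently on compact objects of $\mathcal C_S$, so they vanish in $B_0$. Comparing dimensions gives $B_*=S_*$.

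Finally, let $G\in\mathcal C_S$ be compact. Then $\mathrm{Hom}(L,G)$ is perfect over $\mathrm{End}(L)$, by regularity. So the cofiber $N$ of
$$L\otimes_{\mathrm{End}(L)}\mathrm{Hom}(L,G)\to G$$
is compact and satisfies $\mathrm{Hom}(L,N)=0$. Then $h(N)=0$, so $N/x=0$, and $N=0$ by Nakayama's lemma. Thus $L$ generates. ∎

Return to the strictly henselian ring $R$, with a $K$-line. Applying Proposition 4.4 $n$ times over the $\mathfrak m$-adic completion shows that $\mathcal C$ is trivial there. In particular, **the rank of $A$ is a square**.

### Step 4. Away from the closed point

**Lemma 4.5.** *If $n\ge2$, then $\mathcal C[1/x]$ is trivial for every nonzero $x\in\mathfrak m$.*

*Proof.* The rank of $A$ is a square. So by induction, $\mathcal C$ is étale locally trivial on the punctured spectrum $U$ of $R_0$. Its lines form a torsor under the étale sheaf $\mathcal Pic$ on $U$. We have $\pi_0\mathcal Pic=\mathbb Z/2$ by [MS, Theorem 2.4.6]. Also $\pi_1\mathcal Pic=\mathbb G_m$, and $\pi_{t+1}\mathcal Pic=\pi_t\mathcal O$ for $t\ge1$.

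For the punctured spectrum of a strictly henselian regular local ring of dimension at least $2$, Zariski–Nagata purity gives $H^1(U,\mathbb Z/2)=0$. Purity for the Brauer group [Če] gives $H^2(U,\mathbb G_m)=0$. So our torsor is induced from a torsor under $\tau_{\ge2}\mathcal Pic$.

On affines, the presheaf of spectra $\tau_{\ge2}\mathrm{pic}$ is already a sheaf, by flat descent for its quasi-coherent homotopy groups. Hence torsors under $\tau_{\ge2}\mathcal Pic$ are trivial on every affine open subset of $U$. ∎

### Step 5. Removing the completion

**Proposition 4.6.** *In the notation of Proposition 4.4, a $T$-line over our strictly henselian ring $R$ gives an $S$-line.*

*Proof.* Let $\hat R$ be the $x$-completion of $R$, which is faithfully flat over $R$. Put $\hat S=S\otimes\hat R$. Since $T\otimes\hat R\simeq T$, Proposition 4.4 gives an $\hat S$-line $\hat L$. Formal gluing for module categories [Lu, §7.4], tensored with the dualizable category $\mathcal C_S$, gives
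$$\mathcal C_S\simeq\mathcal C_S[1/x]\times_{\mathcal C_{\hat S}[1/x]}\mathcal C_{\hat S}.$$

If $n=1$, let $Z'\in\mathcal C_S[1/x]$ be any nonzero compact object. If $n\ge2$, let $Z'$ be the base change of a line given by Lemma 4.5. The image of $Z'$ in $\mathcal C_{\hat S}[1/x]$ corresponds to a perfect module $M$ over $\mathcal E=\mathrm{End}(\hat L)[1/x]$. Write $\Lambda_*=\pi_*\mathcal E=\hat S_*[1/x]$.

We claim that $M$ is a sum of shifts of $\mathcal E$. If $n=1$, this holds because $\Lambda_*$ is a graded field. Suppose $n\ge2$, so that $\pi_*\mathrm{End}(M)\cong\Lambda_*$. Localize at a maximal ideal of $\Lambda_0$, and choose elements $y_1,\dots,y_d$ of $\hat R_0$ that give a regular system of parameters there.

The algebra $\mathcal E\otimes_{\hat R}\bigotimes_i\hat R/y_i$ has a graded field as its homotopy. Over this algebra, the endomorphisms of $M/(y)$ are $\mathrm{End}(M)/(y)$, which has dimension one. So $M/(y)$ has dimension one. By (N), the localized $\pi_*M$ is cyclic and $y$ is a regular sequence on it, so it is free of rank one. Thus $\pi_*M$ is an invertible $\Lambda_*$-module. It is free because $\Lambda_0$ is a localization of a regular local ring. This proves the claim.

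We can therefore glue $Z'$ to a finite nonzero sum of shifts of $\hat L$. The result is a compact object $Z\in\mathcal C_S$ such that $\pi_*\mathrm{End}(Z)/\mathfrak m$ is a graded matrix algebra over $K_*$. Since $\pi_0\mathrm{End}(Z)$ is finite over the henselian ring $R_0$, a rank one idempotent lifts. Its image $L$ satisfies $L\otimes\hat R\simeq\hat L$, up to a shift. By faithful flatness, $L$ is an $S$-line. ∎

Starting from the $K$-line and applying Proposition 4.6 for $j=n,\dots,1$ produces a line in $\mathcal C$. This completes the induction, and proves Theorem 4.1 and Theorem B. ∎

## 5. Proof of Corollary C

Let $R\to R'$ be a faithful finite Galois extension. Then $R'$ is a compact generator of $\mathrm{Mod}_R$, so restriction sends compact generators of $\mathcal C_{R'}$ to compact generators of $\mathcal C$.

**(1)** Since $2$ is not a unit in $\mathbb Z$, Theorem B gives $\mathrm{Br}^{\rm big}(KU)=\mathrm{LBr}(KU)$, which is zero [AMS]. So every invertible $KO$-linear category becomes trivial over $KU$, and is compactly generated. Hence $\mathrm{Br}^{\rm big}(KO)=\ker(\mathrm{Br}(KO)\to\mathrm{Br}(KU))$, which is $\mathbb Z/2$ by [GL].

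**(2)** Let $\mathcal C$ be invertible over $TMF$. The maps $TMF[1/3]\to TMF(3)$ and $TMF[1/2]\to TMF(4)$ are faithful Galois extensions [MM], and their targets are regular periodic. By Theorem B and (F2), $\mathcal C$ is compactly generated, say $\mathcal C=\mathrm{LMod}_A$.

For each connected affine scheme $V$ étale over $\mathcal M$, the ring $\mathcal O(V)$ is regular periodic. The rank of $A\otimes\mathcal O(V)$ does not depend on $V$, because $\mathcal M$ is irreducible. Some $V$ has a point of characteristic $2$, so this rank is a square by Theorem B. By Theorem B again, $A$ is étale locally trivial on $\mathcal M$. The numerical statements now follow from the computation of $\mathrm{LBr}(\mathcal M,\mathcal O)$ in [AMS].

**(3)** The ring $\pi_0E$ is strictly henselian, so Theorem 4.1 applies. For odd $p$, a Clifford algebra exists, and it is nontrivial because its rank is $2$. ∎
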